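# Lagrangian Flows and Zariski Dense Entire Curves on Hyperkähler Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A compact hyperkähler manifold of dimension $2n\ge 4$ from either of the two Beauville series is shown to carry, on open sets of nearly full volume, holomorphic actions of $\mathbf C^n$ with Zariski dense Lagrangian orbits. The only assumption is that the real plane spanned by the symplectic class contains no nonzero rational vector. It holds for almost every member of every polarized family. As a consequence, a Zariski dense entire curve with bounded derivative passes through almost every point, which proves Campana's conjecture on entire curves for these manifolds. The construction rests on a stability property of irrational Lagrangian foliations that needs no Diophantine condition.

## 1 Introduction

Campana's conjecture [1], that a special compact Kähler manifold contains a Zariski dense entire curve, is particularly hard to test on simply connected manifolds with trivial canonical bundle. Such a manifold has no holomorphic vector fields, and often no fibrations, from which a curve could be built.

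The conjecture is known for complex tori, for algebraic elliptic and Kummer K3 surfaces [2], and for rationally connected manifolds [3]. In higher dimensions, the basic hyperkähler examples are the two series of Beauville [4]: the deformations of Hilbert schemes of points on a K3 surface, and those of generalized Kummer varieties. All of them contain entire curves [5], and their Kobayashi pseudodistance vanishes [6, 7]. These results do not control the Zariski closure of the curves. For a Hilbert scheme or a Kummer variety itself, the question reduces to one about a surface. However, a projective manifold of Picard rank one is never of this form.

One may try to carry parabolic submanifolds from a special manifold to its deformations. By a theorem of Voisin [8], a compact Lagrangian submanifold survives exactly when the symplectic class still restricts to zero on it. For a compact Lagrangian torus, this imposes a condition on the periods. Noncompact quasi-periodic leaves can adjust their direction instead, but their perturbation theory meets small denominators, as in the work of Arnold [9] and Moser [10]. Under a Diophantine condition, Koike and Uehara [11] glued K3 surfaces containing Levi-flat three-tori with dense leaves, and Lequen [12] deduced that almost every K3 surface contains such tori. In dimension $2n\ge4$ there is a further difficulty, since the equation for the leaves is overdetermined.

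In this paper we overcome both difficulties. Let $X$ be a compact hyperkähler manifold of dimension $2n\geq 4$ in one of the Beauville series. Let $\Omega$ be its holomorphic symplectic form, and let $P\subset H^2(X,\mathbf R)$ be the plane spanned by $[\operatorname{Re}\Omega]$ and $[\operatorname{Im}\Omega]$. We assume that

$$P\cap H^2(X,\mathbf Q)=0. \tag{1.1}$$

Denote by $\mu$ the probability measure proportional to $(\Omega\wedge\overline\Omega)^n$. A subset is called Zariski dense if no proper closed analytic subset contains it. Our result is the following.

*For every $\varepsilon>0$ there is an open set $U\subset X$ with $\mu(U)>1-\varepsilon$ and a locally free holomorphic action of $\mathbf C^n$ on $U$ preserving $\Omega$. Every orbit is Lagrangian and Zariski dense in $X$, and its closure is an embedded real torus of dimension $3n$. Through $\mu$-almost every point of $X$ there passes a Zariski dense entire curve with bounded derivative.*

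In the period domain of a polarized family, the points violating (1.1) form a countable union of real submanifolds of half the real dimension. The result therefore covers almost every projective manifold of the two series, in every dimension and for every type of polarization. To our knowledge, even the existence of one Zariski dense entire curve was not known in this generality. We do not treat the exceptional periods or the two deformation types of O'Grady.

The paper is arranged as follows. The second section is local. We perturb a flat symplectic form on a family of real $3n$-tori with an irrational Lagrangian foliation. We solve a projection of the equation for the leaves by means of a Fourier multiplier which stays bounded at small frequencies. The rank condition on the symplectic form then forces the rest of the equation to hold. Varying the leaves produces $n$ commuting holomorphic flows.

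In the third section we find such flat charts in a Hilbert scheme and in a generalized Kummer variety. The exceptional divisor misses these charts, so the cohomological condition of the second section holds for *all* small deformations. Following Verbitsky's use of Ratner's theorem [5], we then realize $X$ as an arbitrarily small deformation of the model. The entire curves are obtained in the fourth section. Two technical verifications are placed in the Appendices.

## 2 Irrational Lagrangian foliations

### 2.1 Flat model and the equation for the leaves

Let $W$ be a vector space of complex dimension $2n$, with complex structure $J_0$ and complex symplectic form $\Omega_0$. We will use a remark of Hitchin [13]: a real subspace $F$ of real dimension $2n$ on which $\Omega_0$ vanishes is complex. Indeed, $F+J_0F$ is also isotropic, so its complex dimension is at most $n$.

Fix a real splitting $W=E\oplus\mathbf R^n$, a lattice in $E$ with quotient torus $T$, and a bounded open convex set $\Delta\subset\mathbf R^n$. Put $M=T\times\Delta$ and identify its tangent spaces with $W$. We suppose that

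$$E+J_0E=W,\qquad \Omega_0|_{F_0}=0 \tag{2.1}$$

for some subspace $F_0\subset E$ of real dimension $2n$.

Consider a sequence of forms $\Omega_k$ on $M$, each holomorphic symplectic for some complex structure $J_k$. Assume that $\Omega_k\to\Omega_0$ with all derivatives on compact sets. Then $J_k\to J_0$, because the $(0,1)$-vectors form the kernel of $\Omega_k$. Let $F_k\subset E$ be real $2n$-dimensional subspaces converging to $F_0$ such that

(i) the constant form on $T$ representing the class of $\Omega_k|_{T\times\{b\}}$ vanishes on $F_k$;

(ii) the image of $F_k$ is dense in $T$.

We fix an open convex set $\Delta'$ with compact closure in $\Delta$. For the rest of this section we omit the index $k$ and take it large. The symbol $o(1)$ denotes a quantity tending to zero uniformly as $k\to\infty$.

Choose complex linear coordinates on $W$ with

$$\Omega_0=\sum_{j=1}^n dw_j\wedge dz_j,\qquad F_0=\{w=0\},$$

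and put $N=\{z=0\}$. Norms are taken in the standard Hermitian metric of these coordinates. The map

$$\alpha(\xi)=\Omega_0(\xi,\cdot)|_{F_0}$$

identifies $N$ with the $(1,0)$-covectors on $F_0$. We also choose linear isomorphisms $\lambda:F_0\to F$ converging to the identity of $F_0$.

By a leafwise $p$-form we mean a function $T\to\Lambda^pF_0^*\otimes\mathbf C$. Its decomposition into types refers to $J_0$. For $v\in F_0$, let $\nabla_v$ be the derivative along $\lambda v$, and let $D$ be the exterior derivative built from $\nabla$. Given a map $\varphi:T\to M$ and a form $\theta$ on $M$, we set

$$\varphi^\sharp\theta\,(v_1,\dots,v_p)=\theta_\varphi(\nabla_{v_1}\varphi,\dots,\nabla_{v_p}\varphi).$$

Thus $D\varphi^\sharp\theta=\varphi^\sharp d\theta$.

For each $b\in\Delta'$ we look for a map $\varphi(x)=(x,b)+\xi(x)$, with $\xi:T\to N$ of mean zero, satisfying

$$\Theta:=\varphi^\sharp\Omega=0. \tag{2.2}$$

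One can write (see Appendix A)

$$\Omega=\Omega_*+d\beta, \tag{2.3}$$

where $\Omega_*$ is constant, $\Omega_*\to\Omega_0$, and $\beta\to0$ with all derivatives on compact sets. Condition (i) says that $\Omega_*|_F=0$. Hence $\Theta$ is leafwise exact:

$$\Theta=D\big(\alpha(\xi)+B\big), \tag{2.4}$$

$$B(v)=\Omega_*(\xi,\lambda v)-\Omega_0(\xi,v)+\tfrac12\Omega_*(\xi,\nabla_v\xi)+\beta_\varphi(\lambda v+\nabla_v\xi). \tag{2.5}$$

Since $F_0$ and $N$ are isotropic for $\Omega_0$, we have $D\alpha(\xi)(u,v)=\Omega_0(u+\nabla_u\xi,v+\nabla_v\xi)$. Therefore

$$DB(u,v)=\Omega_\varphi(\lambda u+\nabla_u\xi,\lambda v+\nabla_v\xi)-\Omega_0(u+\nabla_u\xi,v+\nabla_v\xi). \tag{2.6}$$

The point of (2.5) and (2.6) is that *both* $B$ and $DB$ involve only $\xi$ and its first leafwise derivatives. They are polynomials in $\nabla\xi$ of degree at most two. Their coefficients are smooth functions of $(x,b,\xi)$ tending to zero with all derivatives.

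### 2.2 The projected equation

On a character $e^{im(x)}$ of $T$, the operator $D$ acts as $i\kappa\wedge$, where $\kappa=m\circ\lambda\in F_0^*$. By (ii), $\kappa\ne0$ whenever $m\neq0$, but $\kappa$ can be arbitrarily small. Moreover, the exact two-forms of a given nonzero frequency form a space of dimension $2n-1$, while $\alpha(\xi)$ has only $n$ components. We deal with both features by acting on the primitive in (2.4).

For a complex covector $C$ on $F_0$, write $C=C'+C''$ for its parts of type $(1,0)$ and $(0,1)$. For real $\kappa\ne0$ we have $|\kappa'|=|\kappa''|=|\kappa|/\sqrt2$. Define

$$S_\kappa C=C'-\frac{\langle C'',\kappa''\rangle}{|\kappa''|^2}\,\kappa'. \tag{2.7}$$

This symbol is modelled on that of the Beurling transform. It is the identity on $(1,0)$-covectors, its norm is at most $\sqrt2$, and $S_\kappa\kappa=0$. The component of $C$ orthogonal to $\kappa$ has length $|\kappa\wedge C|/|\kappa|$. Thus

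$$|S_\kappa C|\le\sqrt2\,|C|,\qquad |\kappa|\,|S_\kappa C|\le\sqrt2\,|\kappa\wedge C|. \tag{2.8}$$

If $S_\kappa C=0$, then $C=c\kappa+C_\perp$, where $C_\perp$ has type $(0,1)$ and is orthogonal to $\kappa''$. In that case $|\kappa\wedge C|=|\kappa||C_\perp|$ and $|(\kappa\wedge C)^{0,2}|=|\kappa''||C_\perp|$, so that

$$S_\kappa C=0\quad\Longrightarrow\quad |\kappa\wedge C|=\sqrt2\,|(\kappa\wedge C)^{0,2}|. \tag{2.9}$$

Let $S$ be the Fourier multiplier equal to $S_\kappa$ for $m\ne0$ and to zero for $m=0$. Fix an integer $s>3n/2+3$, and let $\|\cdot\|_s$ be the norm of the ordinary Sobolev space $H^s(T)$. From (2.8) we get

$$\|SC\|_s+\|\nabla SC\|_s\le\sqrt2\,\big(\|C\|_s+\|DC\|_s\big). \tag{2.10}$$

No arithmetic property of $F$ enters this constant.

Let $\mathcal H$ be the real Banach space of maps $\xi:T\to N$ of mean zero with finite norm $\|\xi\|_s+\|\nabla\xi\|_s$. In place of (2.2) we first solve

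$$\xi=\Psi(b,\xi),\qquad \Psi(b,\xi)=-\alpha^{-1}SB(b,\xi). \tag{2.11}$$

Take a closed ball about zero in $\mathcal H$, of a small radius independent of $k$, on which $\varphi$ has values in a fixed compact subset of $M$. By (2.5), (2.6) and Appendix A, $B$ and $DB$ are smooth $H^s$-valued functions of $(b,\xi)$ near this ball. Their values and first derivatives are $o(1)$. By (2.10), the same holds for $\Psi$ as an $\mathcal H$-valued function.

So $\Psi(b,\cdot)$ is a contraction of the ball. Its fixed point $\xi_b$ depends smoothly on $b$, and

$$\|\xi_b\|_{\mathcal H}+\|\partial_b\xi_b\|_{\mathcal H}=o(1). \tag{2.12}$$

### 2.3 Vanishing of the remainder

We now show that $\xi_b$ solves the full equation (2.2). The general pattern of solving a projected equation and then estimating the remainder by itself is Kuranishi's.

Put $C=\alpha(\xi_b)+B$. Since $\alpha(\xi_b)$ has type $(1,0)$ and mean zero, (2.11) gives $SC=0$. By (2.4), (2.9) and Parseval's identity,

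$$\|\Theta\|_{L^2}=\sqrt2\,\|\Theta^{0,2}\|_{L^2}. \tag{2.13}$$

On the other hand, $\Omega$ has rank $2n$ on $W\otimes\mathbf C$ at every point. The two-forms of this rank form a single orbit of $GL(W\otimes\mathbf C)$, and the orbit map is open onto it. At the point $\varphi(x)$ we may therefore write

$$\Omega_{\varphi(x)}=\sum_j \hat w_j\wedge \hat z_j,$$

with complex covectors $\hat w_j=dw_j+o(1)$ and $\hat z_j=dz_j+o(1)$.

It follows that $\Theta(x)$ vanishes on the common kernel of the $n$ covectors $\hat z_j\circ(\lambda+\nabla\xi_b(x))$ on $F_0\otimes\mathbf C$. By (2.12), this kernel is the graph of a linear map $\epsilon:F_0^{0,1}\to F_0^{1,0}$ of norm $o(1)$. Expanding $\Theta(u+\epsilon u,v+\epsilon v)=0$ for $u,v\in F_0^{0,1}$ gives the pointwise bound

$$|\Theta^{0,2}|\le o(1)\,|\Theta|. \tag{2.14}$$

For large $k$, (2.13) and (2.14) force $\Theta=0$.

We assemble the solutions into one map

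$$\Phi:T\times\Delta'\to M,\qquad \Phi(x,b)=(x,b)+\xi_b(x).$$

Since $H^s\subset C^3$, the map $\Phi$ is of class $C^3$. By (2.12), it tends to the identity in $C^1$. Its lift to the convex set $E\times\Delta'$ differs from the identity by a periodic map with Lipschitz constant less than one. Hence $\Phi$ is a diffeomorphism onto an open set $U\subset M$, and

$$\widetilde\Omega|_F=0,\qquad \text{where }\ \widetilde\Omega=\Phi^*\Omega. \tag{2.15}$$

By Hitchin's remark, the images under $\Phi$ of the leaves of $F$ have complex tangent spaces. They are therefore immersed complex Lagrangian submanifolds of $U$.

### 2.4 Commuting holomorphic flows

We work on $T\times\Delta'$ with the complex structure transported by $\Phi$. For a constant vector $v\in W\otimes\mathbf C$, consider

$$\eta_v=(\iota_v\widetilde\Omega)|_F .$$

The form $d\iota_v\widetilde\Omega=\partial_v\widetilde\Omega$ vanishes on $F$ by (2.15). So $\eta_v$ is closed on each leaf. It has type $(1,0)$ there, because $\widetilde\Omega$ has type $(2,0)$. Thus $\eta_v$ is holomorphic on each leaf.

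Choose $v_1,\dots,v_n\in N$ with $\alpha(v_j)=dz_j$. Let $h_j$ be a primitive of $\eta_{v_j}$ on the universal cover $F$ of a leaf. The holomorphic map $h=(h_1,\dots,h_n)$ has differential uniformly close to the linear isomorphism $z\circ\lambda^{-1}$. Hence it is a global diffeomorphism, and it identifies the cover biholomorphically with $\mathbf C^n$.

For any $v$ we can now write $\eta_v=\sum_j a_j\,dh_j$. The functions $a_j$ are holomorphic, and they are bounded because $T$ is compact. By Liouville's theorem they are constant. Since the leaf is dense in its torus, we obtain

$$\eta_v(x,b)=0\ \text{ for one }x\quad\Longrightarrow\quad \eta_v=0\ \text{ on }T\times\{b\}. \tag{2.16}$$

Let $e_1,\dots,e_n$ be a complex basis of $F_0$, and let $\Omega^{\rm av}$ be the average of $\widetilde\Omega$ over the translations of $T$. Define

$$\sigma_j=\iota_{\lambda e_j}\Omega^{\rm av}. \tag{2.17}$$

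These one-forms are closed, since $\Omega^{\rm av}$ is closed and $T$-invariant. They vanish on $F$. They are linearly independent over $\mathbf C$ at each point, being close to the forms $\iota_{e_j}\Omega_0$.

They also have type $(1,0)$. Indeed, let $v$ be a $(0,1)$-vector at a point $(x,b)$, extended as a constant vector. Then $\iota_v\widetilde\Omega$ vanishes at that point, and (2.16) gives

$$\sigma_j(v)=-\int_{T\times\{b\}}\eta_v(\lambda e_j)\,dx=0 .$$

Hence the $\sigma_j$ are closed holomorphic one-forms on $U$ whose common kernel is tangent to the leaves.

Define holomorphic vector fields on $U$ by $\iota_{Y_j}\Omega=\sigma_j$. They preserve $\Omega$. They are $\Omega$-orthogonal to the Lagrangian leaves, so they form a frame along the leaves. In particular $\Omega(Y_i,Y_j)=0$, and therefore $[Y_i,Y_j]=0$. The real vector fields corresponding to $Y_j$ and $iY_j$ are tangent to the compact tori

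$$T_b=\Phi(T\times\{b\}),$$

so they are complete. Thus the $Y_j$ generate a locally free holomorphic action of $\mathbf C^n$. Its orbits are open in the leaves and hence coincide with them. Finally, the first condition in (2.1) is open, so it is inherited by the tangent spaces of the tori $T_b$.

We have established the following stability property.

*Under assumptions (2.1), (i) and (ii), for all large $k$ there are $C^3$ embeddings $\Phi_k:T\times\Delta'\to M$ tending to the identity in $C^1$. The image of $\Phi_k$ carries a locally free $J_k$-holomorphic action of $\mathbf C^n$ preserving $\Omega_k$. The orbits are the images of the leaves of $F_k$. Each orbit is Lagrangian and dense in one of the tori $T_b$. At every point of $T_b$, its tangent space spans the tangent space of $M$ over $\mathbf C$.*

Note that (i) cannot be dropped, since it follows from (2.15) by averaging over $T$. It plays the role of Voisin's condition for compact Lagrangian submanifolds.

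## 3 The two Beauville series

### 3.1 Flat charts

Let $A=\mathbf R^4/\mathbf Z^4$ be any two-dimensional complex torus, with a constant holomorphic symplectic form $\Omega_A$. We write its points as $(x,y)$, with $x\in\mathbf R^3/\mathbf Z^3$ and $y\in\mathbf R/\mathbf Z$. In each series we choose a model $X_0$, a surface $\Sigma$, a lattice $L$ of rank $n$, and an open simplex $\Delta\subset L\otimes\mathbf R$.

For the first series, $\Sigma$ is the Kummer K3 surface of $A$ and $X_0=\Sigma^{[n]}$. The part $0<y<1/2$ of $A$ embeds in $\Sigma$ with complement of measure zero. We take

$$L=\mathbf Z^n,\qquad \Delta=\{0<y_1<\dots<y_n<1/2\}.$$

For the second series, $\Sigma=A$, and $X_0\subset A^{[n+1]}$ is the fibre over zero of the summation map. We take

$$L=\Big\{l\in\mathbf Z^{n+1}:\sum_j l_j=0\Big\},\qquad \Delta=\Big\{y_0<\dots<y_n<y_0+1,\ \ \sum_j y_j=0\Big\}.$$

A set of $n+1$ distinct points of $\mathbf R/\mathbf Z$ with sum zero has exactly one ordered lift in $\Delta$. Indeed, passing from one cyclically ordered lift to the next increases the sum by one.

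In both cases put

$$W=\mathbf R^4\otimes L,\qquad E=\mathbf R^3\otimes L,\qquad T=E/(\mathbf Z^3\otimes L).$$

Sending a point of $M=T\times\Delta$ to the set of points $(x_j,y_j)$ embeds $M$ in $X_0$ as an open subset of full measure. After normalization, the symplectic form of $X_0$ restricts to the constant form $\Omega_0=\sum_j{\rm pr}_j^*\Omega_A$. Clearly $E+J_0E=W$.

By [4],

$$H^2(X_0,\mathbf Q)=H^2(\Sigma,\mathbf Q)\oplus\mathbf Q\,\delta .$$

Here $\delta$ is the class of the divisor of nonreduced subschemes. Over the reduced subschemes, a class of $\Sigma$ corresponds to the sum of its pullbacks from the factors. Define

$$\rho:H^2(X_0,\mathbf Q)\to\Lambda^2(\mathbf Q^3)^*$$

by $\rho(\delta)=0$ and by restricting classes of $\Sigma$ to the three-torus $y=1/4$. This map is onto, since the classes coming from $A$ already give all constant forms. The divisor $\delta$ does not meet $M$. Therefore, for *every* class $\theta\in H^2(X_0,\mathbf C)$,

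$$\theta|_T=\sum_j{\rm pr}_j^*\rho(\theta). \tag{3.1}$$

The real linear map $\rho([\Omega_0])=\Omega_A|_{\mathbf R^3}:\Lambda^2\mathbf R^3\to\mathbf C$ is onto. For $\theta$ near $[\Omega_0]$, the kernel of $\rho(\theta)$ is thus spanned by a unit bivector $c(\theta)$, which we choose continuously. Every bivector in $\mathbf R^3$ is decomposable, so $c(\theta)$ defines a plane $\Pi(\theta)\subset\mathbf R^3$. By (3.1), the constant form $\theta|_T$ vanishes on

$$F(\theta)=\Pi(\theta)\otimes L . \tag{3.2}$$

Consequently, (2.1) holds with $F_0=F([\Omega_0])$, and condition (i) holds for all small deformations of $X_0$. This includes the deformations on which $\delta$ is no longer of type $(1,1)$.

A plane in $\mathbf R^3$ either is rational or has dense image in $\mathbf R^3/\mathbf Z^3$. So condition (ii) holds unless $c(\theta)$ is proportional to a rational bivector.

### 3.2 Monodromy and Kähler classes

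Return to a manifold $X$ satisfying (1.1). Its second Betti number $b_2$ is $23$ or $7$. The space $V=H^2(X,\mathbf R)$ carries the Beauville–Bogomolov form $q$, which is rational of signature $(3,b_2-3)$, and $H^{1,1}(X,\mathbf R)=P^\perp$. Let $\mathcal C\subset P^\perp$ be the component of $\{q>0\}$ containing the Kähler cone $\mathcal K$. Let $NS$ be the real span of the rational classes in $P^\perp$, and let $G$ be the identity component of $O(V,q)$.

We need the following known facts.

(a) The period map is a local isomorphism on the universal deformation [4]. The union of the Kähler cones is open in the bundle of real $(1,1)$-classes. Parallel transport preserves $q$. It also preserves the orientation of positive three-spaces given by $[\operatorname{Re}\Omega]$, $[\operatorname{Im}\Omega]$ and a Kähler class [14].

(b) The monodromy operators form a subgroup of finite index in $O(H^2(X,\mathbf Z))$ [15, 16]. We denote its intersection with $G$ by $\Gamma$.

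(c) A parallel transport operator between the second cohomology groups of two hyperkähler manifolds is induced by a biholomorphism if it preserves the Hodge structures and takes some Kähler class to a Kähler class ([15]; [14, Theorem 1.3]).

(d) A class in $\mathcal C$ is Kähler if it is positive on all rational curves [17].

(e) If a nilpotent element $\nu\in\mathfrak{so}(V)$ lies in no proper subalgebra defined over $\mathbf Q$, then $\Gamma\exp(\mathbf R\nu)$ is dense in $G$. This is Ratner's orbit closure theorem for an arithmetic lattice [18].

The idea of following a unipotent orbit inside the Kähler cone is due to Verbitsky [5]. We give the argument in full, because we must also secure condition (ii).

By (1.1), $NS$ is a proper subspace of $P^\perp$. Hence $Z=P^\perp\cap NS^\perp$ is nonzero. Integration over a curve is $q$-dual to a class in $NS$, so it vanishes on $Z$. By (d), the open cone $\mathcal O=\mathcal K+Z\subset P^\perp$ satisfies

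$$\mathcal O\cap\mathcal C=\mathcal K. \tag{3.3}$$

The cone $\mathcal C$ contains no affine line. Moving a general Kähler class along a direction in $Z$, we therefore reach a nonzero point of $\mathcal O\cap\partial\mathcal C$.

For a nonzero $\ell\in\partial\mathcal C$ and $a\in P^\perp$ with $q(a,\ell)=0$ and $q(a,a)=-2$, define

$$\nu x=q(x,\ell)a-q(x,a)\ell,\qquad u(t)x=e^{t\nu}x=x+t\nu x+t^2q(x,\ell)\ell. \tag{3.4}$$

The group $u(t)$ fixes $P$ pointwise and preserves $\mathcal C$. In Appendix B we use (1.1) to choose the pair $(\ell,a)$ so that

$$\ell\in\mathcal O,\qquad \ell\notin NS,\qquad \Gamma u(\mathbf R)\ \text{ is dense in }G. \tag{3.5}$$

Identify $H^2(X_0,\mathbf Z)$ with $H^2(X,\mathbf Z)$ by a parallel transport operator. Scale $\Omega$ so that $q(\Omega,\overline\Omega)=q(\Omega_0,\overline\Omega_0)$. Let $\rho^\dagger:\Lambda^2\mathbf R^3\to V$ be the injective rational map defined by $q(\rho^\dagger c,\theta)=\rho(\theta)(c)$. The vector

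$$\ell_0=\rho^\dagger c([\Omega_0])$$

is nonzero and orthogonal to $[\Omega_0]$.

The group $G$ is transitive on positive orthonormal two-frames. The stabilizer of such a frame acts irreducibly on its orthogonal complement. We can thus find $g\in G$ with

$$g[\Omega]=[\Omega_0],\qquad q(g\ell,\ell_0)\ne0. \tag{3.6}$$

For each $R$, the set $\Gamma u([-R,R])$ is closed and nowhere dense in $G$. So (3.5) provides $\gamma_k\in\Gamma$ and $t_k\in\mathbf R$ with

$$g_k=\gamma_ku(t_k)\to g,\qquad |t_k|\to\infty .$$

In particular, $\gamma_k[\Omega]=g_k[\Omega]\to[\Omega_0]$.

By (a), there are small deformations $X_k$ of $X_0$ with these periods. Using a smooth trivialization of the universal deformation, we regard their symplectic forms as forms $\Omega_k$ on the manifold $X_0$, with

$$[\Omega_k]=\gamma_k[\Omega],\qquad \Omega_k\to\Omega_0\ \text{ in }C^\infty. \tag{3.7}$$

Let $\omega_0$ be a Kähler class on $X_0$, and put $\omega=g^{-1}\omega_0$. This is a positive vector in $P^\perp$. It belongs to $\mathcal C$ by the statement on orientations in (a) and the connectedness of $G$. By (3.4), the classes $\omega_k=u(t_k)\omega\in\mathcal C$ satisfy

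$$t_k^{-2}\omega_k\to q(\omega,\ell)\,\ell,\qquad q(\omega,\ell)>0 .$$

The limit lies in the open cone $\mathcal O$. By (3.3), $\omega_k$ is a Kähler class on $X$ for large $k$.

At the same time, $\gamma_k\omega_k=g_k\omega$ has type $(1,1)$ on $X_k$ and tends to $\omega_0$. Hence it is a Kähler class on $X_k$ for large $k$. Applying (c) to $\gamma_k$, we conclude that

$$X_k\cong X\qquad\text{for all large }k. \tag{3.8}$$

### 3.3 The action on $X$

Take $F_k=F([\Omega_k])$ as in (3.2). These subspaces converge to $F_0$ and satisfy (i). To check (ii), put $\ell_k=\rho^\dagger c([\Omega_k])$. Then $\ell_k\to\ell_0$, and $\ell_k$ is orthogonal to $\gamma_k[\Omega]$.

If (ii) fails for some $k$, then $\ell_k$ is proportional to a rational vector, and so $\gamma_k^{-1}\ell_k\in NS$. But $\gamma_k^{-1}=u(t_k)g_k^{-1}$, and (3.4) gives

$$t_k^{-2}\gamma_k^{-1}\ell_k\to q(g^{-1}\ell_0,\ell)\,\ell . \tag{3.9}$$

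By (3.5) and (3.6), this limit is outside the closed subspace $NS$. Thus (ii) holds for all large $k$.

Choose $\Delta'$ with ${\rm vol}\,\Delta'/{\rm vol}\,\Delta>1-\varepsilon$. The stability property of Section 2 gives open sets $U_k\subset X_k$ with locally free holomorphic symplectic actions of $\mathbf C^n$. The orbits are Lagrangian, and their closures are the tori $T_b$. Since $\Phi_k$ tends to the identity in $C^1$ and $M$ has full measure in $X_0$,

$$\frac{\int_{U_k}(\Omega_k\wedge\overline\Omega_k)^n}{\int_{X_k}(\Omega_k\wedge\overline\Omega_k)^n}\ \longrightarrow\ \frac{{\rm vol}\,\Delta'}{{\rm vol}\,\Delta}.$$

We fix a large $k$ and transfer $U_k$ to $X$ by (3.8). The isomorphism takes $\Omega_k$ to a constant multiple of $\Omega$. This gives an open set $U\subset X$ with $\mu(U)>1-\varepsilon$ and the action announced in the Introduction.

## 4 Zariski dense orbits and entire curves

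We first verify that every orbit is Zariski dense. A closed analytic subset containing an orbit contains its closure $T_b$. Let $f$ be a local holomorphic equation of this subset near a point of $T_b$. The differential $df$ is complex linear and vanishes on the tangent spaces of $T_b$. These span the tangent spaces of $X$ over $\mathbf C$, so all first derivatives of $f$ vanish on $T_b$. Repeating the argument shows that all derivatives of $f$ vanish there, and so $f=0$ near the point. The analytic subset therefore has an interior point and equals $X$.

Next we show that a one-parameter subgroup already has dense trajectories in the tori. The argument is that of Pugh and Shub [19].

The action preserves $\mu$ and defines a unitary representation of $\mathbf C^n=\mathbf R^{2n}$ on $L^2(U,\mu)$. In the coordinates $(x,b)$ given by $\Phi$, the measure $\mu$ has a positive continuous density, and the generators form a $C^2$ frame of $F$. An invariant function therefore has zero distributional derivatives along $F$. By (ii), all its nonconstant Fourier modes in $x$ vanish. So the invariant functions are exactly the functions of $b$.

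Let $\tau$ be a finite measure on the dual of $\mathbf R^{2n}$ representing the spectral type of this representation. The vectors fixed by a line $\mathbf R\zeta$ form the spectral subspace of the hyperplane $\zeta^\perp$. For each nonzero covector $\chi$, the set of $\zeta$ with $\chi(\zeta)=0$ has Lebesgue measure zero. By Fubini's theorem,

$$\tau(\zeta^\perp\setminus\{0\})=0\qquad\text{for almost every }\zeta. \tag{4.1}$$

Fix such a $\zeta\ne0$. The functions invariant under its real flow are again just the functions of $b$.

Apply Birkhoff's ergodic theorem to the indicators of the sets $\Phi(Q\times\Delta')$, where $Q$ runs through a countable base of nonempty open subsets of $T$. Almost everywhere, their time averages equal their conditional expectations given $b$, which are positive. Hence, for almost every $p\in U$, the real trajectory of $p$ is dense in the torus $T_b$ containing it.

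For such a point, consider the entire curve

$$f:\mathbf C\to X,\qquad f(t)=(t\zeta)\cdot p. \tag{4.2}$$

Its image is dense in $T_b$ and is therefore Zariski dense in $X$. Its derivative is the value of the vector field $\sum_j\zeta_jY_j$ at a point of the compact set $T_b$, so it is bounded.

The points of $X$ lying on no such curve are thus contained in a set of measure less than $\varepsilon$. Since $\varepsilon$ is arbitrary, they form a null set. This completes the proof of the result stated in the Introduction.

## 5 Conclusion

We have constructed $n$ commuting complete holomorphic flows, on open sets of nearly full volume, for every manifold of the two Beauville series satisfying (1.1). These manifolds need not admit any Lagrangian fibration. The compact Lagrangian tori of a fibration are replaced by quasi-periodic leaves, whose direction changes with the periods.

Several questions remain open.

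The first concerns the periods excluded by (1.1). If $P$ contains a rational vector, the monodromy orbit is no longer dense, and its closure need not contain our models. Further local models would be needed to reach all these cases.

The second concerns other deformation types. Section 2 uses nothing specific to the Beauville series. What is missing for O'Grady's examples is a flat, or asymptotically flat, chart on which the second cohomology restricts as in (3.1).

Finally, we straightened the foliation but not the flows. It would be interesting to know when the action on $T_b$ is conjugate to an action by translations. We expect arithmetic conditions on $F$ to reappear in that problem.

## Appendix A

Here we justify the two analytic statements used in Section 2.

To obtain (2.3), put $\theta=\Omega-\Omega_0$ and fix $b_0\in\Delta$. The radial contraction of $\Delta$ to $b_0$ gives

$$\theta={\rm pr}^*\theta_T+d\beta_1,\qquad \theta_T=\theta|_{T\times\{b_0\}} .$$

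The form $\beta_1$ is given by the homotopy integral, so it tends to zero with all derivatives on compact sets. Hodge theory for a flat metric on the whole torus $T$ gives $\theta_T=\theta_*+d\beta_2$. Here $\theta_*$ is constant, and both $\theta_*$ and $\beta_2$ tend to zero in $C^\infty$. We take

$$\Omega_*=\Omega_0+{\rm pr}^*\theta_*,\qquad \beta=\beta_1+{\rm pr}^*\beta_2 .$$

The restriction of $\Omega_*$ to $E$ is the constant form appearing in (i). The subspace $F$ plays no part in this construction.

For the estimates on $B$ and $DB$, recall that $H^s(T)$ is a Banach algebra continuously embedded in $C^3(T)$. Let $f(x,b,\xi)$ be smooth near the compact set $T\times\overline{\Delta'}\times\{|\xi|\le r\}$. Moser's composition inequality [20, Chapter 13] gives

$$\|f(\cdot,b,\xi(\cdot))\|_s\le {\rm const}\,\|f\|_{C^s}\,(1+\|\xi\|_s)\qquad\text{when }\ \sup|\xi|< r. \tag{A.1}$$

Applied to the derivatives and Taylor remainders of $f$, it shows that $(b,\xi)\mapsto f(\cdot,b,\xi(\cdot))$ is a smooth map into $H^s$. On bounded sets, this map and its first derivative are bounded by a constant times $\|f\|_{C^{s+1}}$.

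Expressions (2.5) and (2.6) are finite sums of such functions multiplied by at most two components of $\nabla\xi$, and the functions $f$ tend to zero with all derivatives. The operator $\nabla:\mathcal H\to H^s$ has norm at most one. Hence $B$, $DB$ and their first derivatives in $(b,\xi)$ are $o(1)$ in $H^s$, with constants independent of $F$.

## Appendix B

Here we prove that the choice (3.5) is possible.

Put $\mathfrak h=\mathfrak{so}(P^\perp)\cong\mathfrak{so}(1,b_2-3)$. This Lie algebra is simple. We claim that no proper subalgebra $\mathfrak l\subset\mathfrak{so}(V)$ defined over $\mathbf Q$ contains $\mathfrak h$.

As an $\mathfrak h$-module,

$$\mathfrak{so}(V)=\Lambda^2P\oplus(P\otimes P^\perp)\oplus\mathfrak h .$$

The trivial, standard and adjoint modules are pairwise nonisomorphic, and the standard one is absolutely irreducible. A subalgebra containing $\mathfrak h$ must therefore have the form

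$$\mathfrak l=\mathfrak a\oplus(P_1\otimes P^\perp)\oplus\mathfrak h,\qquad \mathfrak a\subset\Lambda^2P,\quad P_1\subset P .$$

If $P_1=P$, the brackets generate $\Lambda^2P$, so $\mathfrak l$ is not proper.

If $\dim P_1=1$, then $\mathfrak a=0$, because $\Lambda^2P$ rotates $P_1$. The common kernel of $\mathfrak l$ in $V$ is then the line $P\cap P_1^\perp$.

If $P_1=0$, then $[\mathfrak l,\mathfrak l]=\mathfrak h$, whose common kernel is $P$.

When $\mathfrak l$ is defined over $\mathbf Q$, these kernels are rational subspaces. In the last two cases this contradicts (1.1), which proves the claim.

The pairs $(\ell,a)$ allowed in (3.4) form a connected real analytic manifold $\mathcal P$. The corresponding elements $\nu$ span a nonzero ideal of $\mathfrak h$, and hence all of $\mathfrak h$. By the claim, for each proper rational subalgebra $\mathfrak l$ the condition $\nu\in\mathfrak l$ defines a proper closed analytic subset of $\mathcal P$. Such a subset is nowhere dense, and there are only countably many $\mathfrak l$. The condition $\ell\in NS$ also defines a proper closed analytic subset, since $\partial\mathcal C$ spans $P^\perp$.

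The condition $\ell\in\mathcal O$ defines a nonempty open subset of $\mathcal P$, as shown after (3.3). By Baire's theorem, it contains a pair outside all the exceptional subsets. By fact (e), this pair satisfies (3.5).

## References

[1] F. Campana, Orbifolds, special varieties and classification theory, Ann. Inst. Fourier 54 (2004), 499–630.

[2] G. Buzzard and S. Lu, Algebraic surfaces holomorphically dominable by $\mathbf C^2$, Invent. Math. 139 (2000), 617–659.

[3] F. Campana and J. Winkelmann, Dense entire curves in rationally connected manifolds, Algebraic Geometry 10 (2023).

[4] A. Beauville, Variétés kählériennes dont la première classe de Chern est nulle, J. Differential Geom. 18 (1983), 755–782.

[5] M. Verbitsky, Ergodic complex structures on hyperkähler manifolds, Acta Math. 215 (2015), 161–182; erratum, arXiv:1708.05802.

[6] L. Kamenova, S. Lu and M. Verbitsky, Kobayashi pseudometric on hyperkähler manifolds, J. London Math. Soc. 90 (2014), 436–450.

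[7] L. Kamenova and C. Lehn, Non-hyperbolicity of holomorphic symplectic varieties, arXiv:2212.11411.

[8] C. Voisin, Sur la stabilité des sous-variétés lagrangiennes des variétés symplectiques holomorphes, in *Complex Projective Geometry*, London Math. Soc. Lecture Notes 179 (1992), 294–303.

[9] V. I. Arnold, Bifurcations of invariant manifolds of differential equations and normal forms of neighborhoods of elliptic curves, Funct. Anal. Appl. 10 (1976), 249–259.

[10] J. Moser, On the persistence of pseudo-holomorphic curves on an almost complex torus, Invent. Math. 119 (1995), 401–442.

[11] T. Koike and T. Uehara, A gluing construction of K3 surfaces, arXiv:1903.01444; A gluing construction of projective K3 surfaces, Épijournal Géom. Algébrique 6 (2022).

[12] F. Lequen, Presque toute surface K3 contient une infinité d'hypersurfaces Levi-plates linéaires, J. Éc. polytech. Math. 10 (2023).

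[13] N. Hitchin, The moduli space of complex Lagrangian submanifolds, Asian J. Math. 3 (1999), 77–91.

[14] E. Markman, A survey of Torelli and monodromy results for holomorphic-symplectic varieties, in *Complex and Differential Geometry*, Springer Proc. Math. 8 (2011), 257–322.

[15] M. Verbitsky, Mapping class group and a global Torelli theorem for hyperkähler manifolds, Duke Math. J. 162 (2013), 2929–2986; errata, Duke Math. J. 169 (2020).

[16] B. Bakker and C. Lehn, The global moduli theory of symplectic varieties, J. Reine Angew. Math. 790 (2022), 223–265.

[17] D. Huybrechts, The Kähler cone of a compact hyperkähler manifold, Math. Ann. 326 (2003), 499–513; S. Boucksom, Le cône kählérien d'une variété hyperkählérienne, C. R. Acad. Sci. Paris 333 (2001), 935–938.

[18] M. Ratner, Raghunathan's topological conjecture and distributions of unipotent flows, Duke Math. J. 63 (1991), 235–280; N. Shah, Uniformly distributed orbits of certain flows on homogeneous spaces, Math. Ann. 289 (1991), 315–334.

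[19] C. Pugh and M. Shub, Ergodic elements of ergodic actions, Compositio Math. 23 (1971), 115–122.

[20] M. Taylor, *Partial Differential Equations III: Nonlinear Equations*, Springer, 1996.
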